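\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\eop}{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\title{{\bf Kempe chains and Albertson's conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  \setlength{\parindent}{0em}
  For a graph $G$, let $\crn(G)$ denote the least number of crossings in a drawing of $G$ in the plane,
  and let $\chi(G)$ denote its chromatic number.
  {\sc Albertson} conjectured that $\chi(G) \geq r$ implies $\crn(G) \geq \crn(K_r)$.
  This has been verified for $r \leq 29$. We prove it for all $r$.
  Moreover, if $r \geq 19$, $\chi(G) \geq r$, and $G$ does not contain $K_r$, then $\crn(G) > \crn(K_r)$.
  The main step uses the Kempe chains between the vertices of a transversal to draw a large complete graph,
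  in such a way that the crossings in the rest of $G$ can still be counted.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple. For basic facts on drawings see \cite{Schaefer}.
We write $G(A)$ for the subgraph induced by $A \subseteq V(G)$, and call $A$ an {\em anticlique} if $G(A)$ has no edges.
A {\em coloring} is a partition of $V(G)$ into anticliques, its {\em classes}, and $\chi(G)$ is the least size of a coloring.
A {\em transversal} of a family of classes consists of one vertex from each of them.
The graph $G$ is {\em $r$-critical} if $\chi(G)=r$ and $\chi(H)<r$ for all proper subgraphs $H$.
In such a graph, the {\em excess} $x(a):=d_G(a)-(r-1)$ of every vertex $a$ is nonnegative, and we set $x(A):=\sum_{a \in A} x(a)$.
The {\em crossing number} $\crn(G)$ is the least number of crossings in a drawing of $G$ in the plane.
A drawing which attains it is {\em optimal}; there, any two crossing edges have four distinct endvertices.
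We abbreviate $c_r:=\crn(K_r)$.

In 2007, {\sc Albertson} conjectured that $\chi(G) \geq r$ implies $\crn(G) \geq c_r$ (see \cite{ACF}).
The case $r=5$ is equivalent to the four-color-theorem.
The conjecture was proved for $r=6$ by {\sc Oporowski} and {\sc Zhao} \cite{OZ},
for $r \leq 12$ by {\sc Albertson}, {\sc Cranston}, and {\sc Fox} \cite{ACF},
for $r \leq 16$ by {\sc Bar\'at} and {\sc T\'oth} \cite{BT}, and for $r \leq 18$ by {\sc Ackerman} \cite{Ackerman}.
Preprints of {\sc Cranston} \cite{Cranston} and of {\sc Cao} and {\sc Mehat} \cite{CM} reach $r \leq 24$ and $r \leq 29$, respectively.
For general $r$, the known results restrict the order $n$ of an $r$-critical counterexample.
{\sc Fox}, {\sc Pach}, and {\sc Suk} \cite{FPS} excluded $n \leq 1.4(r-1)$ for large $r$,
and {\sc Cranston} \cite{Cranston} excluded $1.228r \leq n \leq 1.768r$ and $n \geq 2.82r$.
In particular, the orders around $2r$ remained open. Here we settle the conjecture.

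\begin{theorem}
  \label{T1}
  If $\chi(G) \geq r$ then $\crn(G) \geq \crn(K_r)$.
\end{theorem}

Every graph with $\chi(G) \geq r$ has an $r$-critical subgraph.
So, by {\sc Ackerman}'s result for $r \leq 18$, it suffices to prove the following.

\begin{theorem}
  \label{T2}
  If $r \geq 19$ and $G$ is an $r$-critical graph other than $K_r$ then $\crn(G) > \crn(K_r)$.
\end{theorem}

Our starting point is the method of {\sc Kriesell} \cite{Kriesell} for colorings in which any two classes induce a connected graph.
He picks a transversal inside the neighborhood of one vertex and joins its members by {\em Kempe chains},
that is, within the unions of two classes. The chains are disjoint enough to give a clique minor rooted at the transversal.
A critical graph need not have such a coloring. However, if $v$ is a vertex of small excess,
then most classes of an optimal coloring of $G-v$ contain just one neighbor of $v$, and these neighbors are still pairwise joined by Kempe chains.
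We use the chains to draw a complete graph on the transversal, and we charge the nonadjacent pairs of the transversal
to the excess of vertices on the chains.

\begin{theorem}
  \label{T3}
  Let $G$ be $r$-critical, let $v$ be a vertex of excess $\delta \leq r-1$, and let $Y$ be the set of vertices distinct from and nonadjacent to $v$.
  Then there exists a set $U$, consisting of $v$ and $r-1-\delta$ of its neighbors, such that the number $\nu$ of nonadjacent pairs in $U$ satisfies
  \begin{itemize}
    \item[(i)] $2\nu \leq x(Y)+|Y|$, and
    \item[(ii)] $\crn(G) \geq c_{r-\delta}+\crn(G-U)-\binom{\nu}{2}$.
  \end{itemize}
\end{theorem}

That these chains form an immersion of a complete graph is known from the work of
{\sc Abu-Khzam} and {\sc Langston} \cite{AL} and of {\sc Gauthier}, {\sc Le}, and {\sc Wollan} \cite{GLW}.
Immersions were applied to {\sc Albertson}'s conjecture in \cite{OZ,FPS,CM}; the closest argument is that of \cite{CM},
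where the chains at a vertex of excess $0$ are used.
What we add is the bound (i) and the term $\crn(G-U)$ in (ii).
When $n$ is near $2r$, this term pays both for the $\delta$ missing vertices and for the crossings among the chains.
The exact value of $c_r$ is never needed.

Section \ref{S2} contains the proof of Theorem \ref{T3}. In Section \ref{S3} we prepare some estimates for crossing numbers,
and in Section \ref{S4} we deduce Theorem \ref{T2}. Two questions are raised in Section \ref{S5}.

\section{Kempe chains and crossing numbers}
\label{S2}

Part (i) rests on a recoloring step familiar from the proof of {\sc Brooks}' Theorem by {\sc Melnikov} and {\sc Vizing} \cite{MV}:
a vertex which has no neighbor in some other class can be moved out of a Kempe chain.

\medskip
\noindent{\bf Proof of Theorem \ref{T3}.}
Set $k:=r-1$ and let ${\mathfrak C}$ be a coloring of $G-v$ of size $k$.
As $\chi(G)>k$, the vertex $v$ has a neighbor in every class of every coloring of $G-v$ of size $k$.
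Since $d_G(v)=k+\delta$, there are distinct classes $C_1,\dots,C_{k-\delta} \in {\mathfrak C}$ such that $v$ has exactly one neighbor $z_i$ in each $C_i$.
Set $U:=\{v,z_1,\dots,z_{k-\delta}\}$.

Call a vertex of $C_i$ {\em full} if it has a neighbor in each of the other $k-1$ classes of ${\mathfrak C}$, and let $F_i$ be the set of full vertices of $C_i$.
We have $z_i \in F_i$, for otherwise we could move $z_i$ to another class and put $v$ in its place.
We claim that
\begin{equation}
  \label{E1}
  G(F_i \cup C_j) \mbox{ contains a $z_i,z_j$-path whenever $i \neq j$.}
\end{equation}
Fix $i$ and move every vertex of $C_i \setminus F_i$ to another class in which it has no neighbor.
As $C_i$ is an anticlique, this yields a coloring of $G-v$ of size $k$.
It has the classes $F_i$ and $C_j \cup A$ for some $A \subseteq C_i \setminus F_i$, and $z_i,z_j$ are the only neighbors of $v$ in these two.
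If $z_i,z_j$ were in different components of $G(F_i \cup C_j \cup A)$, then exchanging the two colors on the component of $z_i$
would produce a class without a neighbor of $v$, which is impossible.
The vertices of $A$ are isolated in $G(F_i \cup C_j \cup A)$, so (\ref{E1}) follows.

For each of the $2\nu$ ordered pairs $(i,j)$ such that $z_i,z_j$ are distinct and nonadjacent, take a path as in (\ref{E1})
and charge $(i,j)$ to the neighbor $a$ of $z_j$ on it.
Then $a \in F_i \setminus \{z_i\} \subseteq Y$, and $a$ has two neighbors in $C_j$.
The pairs charged to a given vertex $a$ all have the same $i$, and thus have distinct $j$.
If there are $\ell \geq 1$ of them then $d_G(a) \geq k-1+\ell$, because $a$ is full. So $\ell \leq x(a)+1$, and summing over $Y$ proves (i).

For (ii), choose a $z_i,z_j$-path in $G(C_i \cup C_j)$ for each of the $\nu$ nonadjacent pairs.
These paths are pairwise edge-disjoint, have no inner vertex in $U$, and use no edge of $G(U)$.
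Take an optimal drawing of $G$, call the edges of $G(U)$ {\em red}, and let $b$ be the number of crossings which involve at least one red edge. Then
\[ \crn(G) \geq b+\crn(G-U). \]
Regard each of the $\nu$ paths as a single {\em blue} curve, and erase everything except for $U$, the red edges, and the blue curves.
Perturb the blue curves in small discs around the former vertices outside $U$, so that they are in general position.
No red edge meets these discs.
We obtain a drawing of the complete graph on $U$, possibly with self-crossing blue curves.
As the paths are edge-disjoint, at most $b$ of its crossings involve a red edge.

Among all drawings of this two-colored complete graph in which at most $b$ crossings involve a red edge,
take one with the fewest blue-blue crossings, self-crossings included.
No blue curve crosses itself, since we could delete the loop.
Suppose that two blue curves cross at two points. Exchange their arcs between these points.
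The two crossings turn into touchings, which a small perturbation removes, and all other crossing points keep their colors.
This contradicts our choice.
So there are at most $\binom{\nu}{2}$ blue-blue crossings, whence $c_{r-\delta} \leq b+\binom{\nu}{2}$. This proves (ii).
\eop

\section{Edge density and crossing numbers}
\label{S3}

We need the following inequality of {\sc B\"ungener} and {\sc Kaufmann}.

\begin{theorem} \cite{BK}
  \label{T4}
  Every graph $H$ with $n \geq 3$ vertices and $m$ edges satisfies $\crn(H) \geq 5m-\frac{203}{9}(n-2)$.
\end{theorem}

As in earlier work on the conjecture \cite{BT,Ackerman,Cranston}, we apply it to random induced subgraphs.
Let $(n)_j:=n(n-1)\cdots(n-j+1)$ and $B_s:=\lfloor \frac{203}{9}(s-2) \rfloor$.
Take an optimal drawing of $H$ and average Theorem \ref{T4} over all induced subgraphs on $s$ vertices, where $4 \leq s \leq n$.
Since crossing numbers are integers, we get
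\begin{equation}
  \label{E2}
  \crn(H) \cdot \frac{(s)_4}{(n)_4} \geq 5m \cdot \frac{(s)_2}{(n)_2}-B_s.
\end{equation}

\begin{lemma}
  \label{L1}
  If $H$ has average degree $d \geq 10$ then $\crn(H) \geq (d-1)^4/114$.
\end{lemma}

\noindent{\bf Proof.}
Let $n:=|V(H)|$ and let $s$ be the least integer for which $t:=d(s-1)/(n-1)$ is at least $9.5$.
From $10 \leq d \leq n-1$ we get $11 \leq s \leq n$ and $t<10.5$.
The function $(z+1)_4/z^4=(1-1/z^2)(1-2/z)$ increases for $z \geq 2$, and $(d+1)_4 \geq (d-1)^4$. Hence
\[ (n)_4 \geq \frac{(n-1)^4}{d^4}(d-1)^4=\frac{(s-1)^4}{t^4}(d-1)^4. \]
Moreover, $(s-1)^4/(s)_4 \geq (s-1)/(s-3)$.
The right hand side of (\ref{E2}) is at least $\frac52 ts-\frac{203}{9}(s-2)>0$, so that
\[ \crn(H) \geq \frac{(d-1)^4}{9t^4}\, g(t), \quad \mbox{where } g(t):=\big((22.5t-203)s+406\big)\frac{s-1}{s-3}. \]
It remains to show $g(t) \geq 9t^4/114$. For fixed $s$, the function $g$ is linear in $t$ and $t^4$ is convex,
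so it suffices to check $t=9.5$ and $t=10.5$, where $9t^4/114$ is less than $644$ and $960$, respectively.
With $\sigma:=s-3 \geq 8$ we have
\begin{align*}
  g(9.5) &= 10.75\sigma+459.75+876.5/\sigma \geq 459.75+2\sqrt{10.75 \cdot 876.5}>653,\\
  g(10.5) &= 33.25\sigma+572.25+1011.5/\sigma>964,
\end{align*}
because the last expression increases for $\sigma \geq 8$.
\eop

For complete graphs we use two classical facts, both to be found in \cite{Guy}: the value $c_{10}=60$, and the upper bound
\begin{equation}
  \label{E3}
  c_j \leq \frac14 \Big\lfloor \frac{j}{2} \Big\rfloor \Big\lfloor \frac{j-1}{2} \Big\rfloor
  \Big\lfloor \frac{j-2}{2} \Big\rfloor \Big\lfloor \frac{j-3}{2} \Big\rfloor \leq \frac{(j-1)^2(j-3)^2}{64}.
\end{equation}
The next Lemma combines them with the standard arguments of deleting and of duplicating a vertex (for the latter, see \cite{CRS}).

\begin{lemma}
  \label{L2}
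  We have $c_{j+1}-c_j \leq (j)_3/16$ for $j \geq 3$, and $c_{j+1}-c_j \geq (j)_3/21$ for $j \geq 10$.
\end{lemma}

\noindent{\bf Proof.}
In an optimal drawing of $K_j$, some vertex $a$ has at most $4c_j/j$ crossings on its edges.
These edges leave a small disc around $a$ at $j-1$ points, and we may assume that
$\lfloor (j-1)/2 \rfloor$ of them lie above the horizontal diameter and the others below.
Replace $a$ by two adjacent vertices on this diameter, join both to all $j-1$ points by straight segments,
and continue along two parallel copies of each old edge.
Inside the disc there is one crossing for each pair of points on the same side, which makes at most $(j-2)^2/4$. By (\ref{E3}),
\[ 16(c_{j+1}-c_j) \leq \frac{(j-1)^2(j-3)^2}{j}+4(j-2)^2=j^3-4j^2+6j-8+\frac9j \leq (j)_3. \]
Counting the crossings in the copies of $K_j$ in an optimal drawing of $K_{j+1}$ gives $(j-3)c_{j+1} \geq (j+1)c_j$.
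So $c_j/(j)_4$ is nondecreasing, and it equals $1/84$ for $j=10$. For $j \geq 10$ we get $c_{j+1}-c_j \geq 4c_j/(j-3) \geq (j)_3/21$.
\eop

In an almost complete graph, we draw missing edges along paths of length two, in the spirit of {\sc Leighton}'s embedding method \cite{Leighton}.

\begin{lemma}
  \label{L3}
  If $H$ has $t \leq n$ vertices and $\nu$ nonadjacent pairs then $\crn(H) \geq c_t-\nu (n-1)^2/8$.
\end{lemma}

\noindent{\bf Proof.}
Fix $n$, set $\mu:=(n-1)^2/8$, and use induction on $t+\nu$. We may assume $t \geq 5$ and $\nu \geq 1$.
Set $\Delta:=c_t-c_{t-1}$. Take an optimal drawing of $H$. For a vertex $a$, let $\ell(a)$ be the number of crossings on the edges at $a$,
and let $\bar d(a):=t-1-d_H(a)$. If $\ell(a) \geq \Delta-\mu \bar d(a)$ for some $a$ then, by induction,
\[ \crn(H) \geq \crn(H-a)+\ell(a) \geq c_{t-1}-\mu(\nu-\bar d(a))+\ell(a) \geq c_t-\mu\nu. \]
So assume that $\ell(a)<\Delta-\mu \bar d(a)$ for all $a$.
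Let $a,b$ be distinct nonadjacent vertices, and let $g$ be the number of their common neighbors. Then $t-\bar d(a)-\bar d(b) \leq g \leq t-2$.
For every common neighbor $z$, we can draw a new edge $ab$ closely along the path $azb$,
on the side where it crosses at most $(t-3)/2$ edges near $z$.
Taken together, these $g$ alternative routes have at most
\[ \ell(a)+\ell(b)+\frac{(t-2)(t-3)}{2}<2\Delta+\frac{(t-2)(t-3)}{2}-\mu\big(\bar d(a)+\bar d(b)\big) \]
crossings with the drawing. By Lemma \ref{L2}, $2\Delta+(t-2)(t-3)/2 \leq (t-2)(t^2-9)/8 \leq \mu t$.
So the total is less than $\mu g$. Hence $g>0$, and one of the routes has fewer than $\mu$ crossings.
By induction, $\crn(H) \geq \crn(H+ab)-\mu \geq c_t-\mu\nu$.
\eop

\section{Critical graphs and Albertson's conjecture}
\label{S4}

The last ingredient is a theorem of {\sc Gallai}.

\begin{theorem} \cite{Gallai}
  \label{T5}
  An $r$-critical graph whose complementary graph is connected has at least $2r-1$ vertices.
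\end{theorem}

\noindent{\bf Proof of Theorem \ref{T2}.}
Suppose, to the contrary, that $\crn(G) \leq c_r$. Let $G$ have $n$ vertices and $m$ edges, and set
\[ k:=r-1 \geq 18, \qquad p:=n-r \geq 1, \qquad X:=x(V(G))=2m-kn. \]
By (\ref{E3}), $\crn(G) \leq k^2(k-2)^2/64$.

Let $G_1,\dots,G_h$ be the subgraphs of $G$ induced by the components of $\overline{G}$.
Set $n_i:=|V(G_i)|$, $r_i:=\chi(G_i)$, and $p_i:=n_i-r_i$.
Then $G_i$ is $r_i$-critical, $\sum r_i=r$, and $\sum p_i=p$. By Theorem \ref{T5}, $n_i \leq 2p_i+1$.
A vertex of $G_i$ has at least $r_i-1$ neighbors in $G_i$.
So it is nonadjacent to at most $p_i$ other vertices of $G$, and its excess is at least $p-p_i$.
It follows that
\begin{equation}
  \label{E4}
  |E(\overline{G})| \leq p\big(p+\tfrac12\big) \quad \mbox{and} \quad X=np-2|E(\overline{G})| \geq p(k-p).
\end{equation}

\medskip
\noindent{\bf Claim 1.} $k/4<p<5k/2$.

Suppose that $p \leq k/4$. The mean of $r,\dots,n-1$ is $z:=k+(p+1)/2$.
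From $k \geq 18$ we get $z \geq 4(p+\frac12)$ and $z-2 \geq \frac56(k+p)=\frac56(n-1)$. By Lemma \ref{L2} and convexity,
\[ c_n-c_r \geq \frac{pz(z-2)^2}{21} \geq \frac{25}{189}\, p\big(p+\tfrac12\big)(n-1)^2. \]
As $25/189>1/8$, Lemma \ref{L3} and (\ref{E4}) yield $\crn(G)>c_r$, a contradiction.

Suppose that $p \geq 5k/2$. In an optimal drawing of $G$, keep each vertex independently with probability $\pi:=13.5/k$.
By Theorem \ref{T4}, $\crn(H) \geq 5|E(H)|-\frac{203}{9}|V(H)|$ for all graphs $H$.
So $\pi^4\crn(G) \geq 5\pi^2m-\frac{203}{9}\pi n$. With $m \geq kn/2$ and $n>3.5k$ we get $\crn(G) \geq nk^3/220>k^4/64$, a contradiction.
This proves Claim 1.

\medskip
Let us define
\[ p_0:=\min\{p,k\}, \qquad q:=k-p_0, \qquad X_0:=\frac{2}{13}k^2+\frac15 kq-\frac32 k+q. \]

\noindent{\bf Claim 2.} $q \leq k/4$ and $X+p \leq X_0+p_0$.

For $4 \leq s \leq n$, set $\alpha:=(s-2)(s-3)/160$ and $\beta:=2B_s/(5s(s-1))$. Solving (\ref{E2}) for $m$ gives
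\[ X \leq f_s(n):=\frac{\alpha k^2(k-2)^2}{(n-2)(n-3)}+\beta n(n-1)-kn, \]
and $f_s$ is a convex function of the real variable $n>3$.
Write $n=yk+1$, so that $p=(y-1)k$. By Claim 1, only $1.25 \leq y \leq 3.5$ matters.
With $\varepsilon:=1/k$ and $\gamma:=\min\{4-3/y,\,5/2\}$ we have
\[ (1-2\varepsilon)^2 \leq (1-\gamma\varepsilon)(1-\varepsilon/y)(1-2\varepsilon/y). \]
Indeed, for $1 \leq y \leq 2$ the right hand side exceeds the left hand side by
\[ \varepsilon^2\big(12/y-(7+2\gamma\varepsilon)/y^2-4\big) \geq 4\varepsilon^2(y-1)(2-y)/y^2 \geq 0, \]
and for $y \geq 2$ the right hand side increases with $y$. Therefore,
\[ f_s(yk+1) \leq \xi k^2-\eta k, \quad \mbox{where } \xi:=\frac{\alpha}{y^2}+\beta y^2-y \mbox{ and } \eta:=\frac{\gamma\alpha}{y^2}+1-\beta y. \]
We cover the range of $y$ by seven intervals and fix one $s$ for each; in all cases $s \leq n$.
The table shows $\xi$, rounded up, and $\eta$, rounded down, at the ends of the intervals.
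\begin{center}
\begin{tabular}{c|cc|cc|cc}
  & & & \multicolumn{2}{c|}{left end} & \multicolumn{2}{c}{right end} \\
  interval & $s$ & $B_s$ & $\xi$ & $\eta$ & $\xi$ & $\eta$ \\ \hline
  $[1.25,\,1.50]$ & 13 & 248 & 0.184 & 0.90 & 0.237 & 0.65 \\
  $[1.50,\,1.75]$ & 18 & 360 & 0.226 & 1.62 & 0.181 & 1.29 \\ \hline
  $[1.75,\,1.95]$ & 21 & 428 & 0.197 & 1.88 & 0.163 & 1.58 \\
  $[1.95,\,2.00]$ & 23 & 473 & 0.163 & 1.97 & 0.152 & 1.89 \\
  $[2.00,\,2.15]$ & 23 & 473 & 0.152 & 1.89 & 0.147 & 1.61 \\
  $[2.15,\,2.50]$ & 27 & 563 & 0.145 & 2.33 & 0.105 & 1.69 \\
  $[2.50,\,3.50]$ & 36 & 766 & 0.142 & 3.19 & 0.052 & 1.58
\end{tabular}
\end{center}
At the ends of the first two intervals, $\xi<(y-1)(2-y)$ and $\eta>0$, so that $f_s(n)<p(k-p)$.
As $f_s(n)-p(k-p)$ is convex in $y$, this holds throughout these intervals, and (\ref{E4}) excludes them.
Hence $y>1.75$ and $q \leq k/4$. On each of the other five intervals,
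\[ X_0+p_0-p=\xi_0k^2-\big(y-\tfrac12\big)k, \quad \mbox{where } \xi_0:=\tfrac{2}{13}+\tfrac15\max\{2-y,0\}, \]
is linear in $y$. At their ends, the table gives $\xi \leq \xi_0$ and $18(\xi_0-\xi) \geq y-\frac12-\eta$.
As $k \geq 18$, we get $f_s(n) \leq X_0+p_0-p$ at the ends, and by convexity everywhere in between. This proves Claim 2.

\medskip
Let $v$ be a vertex of minimum degree in $G$, and let $\delta:=x(v)$.

\medskip
\noindent{\bf Claim 3.} $\delta \leq k/13-q/4-3/4$.

By Claim 2, $\delta n \leq X \leq X_0$. If $q=0$ then $n>2k$, and the claim follows.
So let $q>0$, that is, $3k/4 \leq p=k-q<k$. Then $\delta \leq X_0/n<k/4 \leq p/3$.
We may assume that $p_1$ is the largest of the $p_i$. Set $p':=\max\{p_1,p-p_1\}$, so that $p/2 \leq p' \leq p$.
For $i \geq 2$ we have $p-p_i \geq p'$. So all vertices outside $G_1$ have excess at least $p'$, and there are at least $n-2p'-1>0$ of them. Hence
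\[ X \geq \delta n+(n-2p'-1)(p'-\delta). \]
The last product is concave in $p'$. It equals $q(p-\delta)$ for $p'=p$, and $k(p/2-\delta)$ for $p'=p/2$.
The second value is at least the first, since $q \leq k/4$ and $\delta \leq p/3$.
Thus $X_0 \geq \delta n+q(p-\delta) \geq 2p\delta+pq$. On the other hand,
\[ 2p\Big(\frac{k}{13}-\frac{q}{4}-\frac34\Big)+pq-X_0=q\Big(\frac{19}{130}k-\frac{q}{2}+\frac12\Big) \geq 0. \]
This proves Claim 3.

\medskip
Now we apply Theorem \ref{T3} to $v$, and obtain $U$, $Y$, and $\nu$.
Let $W$ be the set of neighbors of $v$ outside $U$. Then $u:=|U|=k+1-\delta$, $|W|=2\delta$, and $|Y|=p-\delta$.
The graph $R:=G-U$ has the $p+\delta$ vertices of $W \cup Y$. Set
\[ M:=x(Y)+|Y|, \qquad M_0:=(\delta+1)(p_0-\delta), \qquad w:=p_0+\delta. \]
We have $2\nu \leq M$ by Theorem \ref{T3}(i), and $w \leq \frac{14}{13}k-q$ by Claim 3.
As every vertex has excess at least $\delta$, we also have $M \geq M_0 \geq 0$, $x(W) \geq 2\delta^2$, and $x(U) \geq \delta u$.
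Since $X+p=x(U)+x(W)+M+\delta$, Claim 2 gives
\begin{equation}
  \label{E5}
  x(U)+M \leq X_0+p_0-2\delta^2-\delta.
\end{equation}
By Theorem \ref{T3}(ii),
\begin{equation}
  \label{E6}
  64(\crn(G)-c_r) \geq 64\crn(R)-64(c_r-c_{r-\delta})-8M^2,
\end{equation}
and we finish the proof by showing that the right hand side is positive.

We start with $\crn(R)$. The number of edges between $U$ and $V(R)$ is
\[ ku+x(U)-\big(u(u-1)-2\nu\big) \leq \delta u+x(U)+M. \]
The degrees in $G$ of the vertices of $R$ sum up to $k(p+\delta)+x(W)+x(Y)$. Subtracting, we get
\[ 2|E(R)| \geq (k-1)(p+\delta)-L, \quad \mbox{where } L:=\delta u+x(U)-2\delta^2-2\delta. \]
By Claim 3, $L \geq 0$. So the average degree $d$ of $R$ satisfies $d-1 \geq k-2-L/w$.
From (\ref{E5}) and the definition of $M_0$ we obtain
\begin{equation}
  \label{E7}
  L \leq L_0-(M-M_0), \quad \mbox{where } L_0:=X_0+\delta q-4\delta^2.
\end{equation}
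The tangent to $z^4$ at $z=0.9k$ is $2.916k^3z-1.9683k^4$. So Lemma \ref{L1} gives
$114\crn(R) \geq 2.916k^3(d-1)-1.9683k^4$. This also holds if $d<10$, because then the right hand side is negative. Hence
\begin{equation}
  \label{E8}
  64\crn(R) \geq 0.532k^4-1.638k^3(2+L/w).
\end{equation}

Next we compare $M$ with $M_0$. We have $M_0 \leq \delta u+p_0 \leq x(U)+p_0$. By (\ref{E5}) and $k \geq 18$,
\[ M+M_0 \leq X_0+2p_0 \leq \frac{2}{13}k^2+\frac15kq+\frac{k}{2} \leq \frac{k}{5}\Big(\frac{12}{13}k+q\Big). \]
As $(\frac{12}{13}k+q)(\frac{14}{13}k-q) \leq k^2$, we get $(M+M_0)w \leq k^3/5$, and therefore
\begin{equation}
  \label{E9}
  8M^2 \leq 8M_0^2+1.6k^3(M-M_0)/w.
\end{equation}

Finally, Lemma \ref{L2} gives $64(c_r-c_{r-\delta}) \leq 4\sum_{j=k-\delta}^{k-1}j^3 \leq k^4-(k-\delta)^4$.
Moreover, $8M_0^2 \leq 8\delta^2(k-\delta)^2+(16\delta+8)k^2$, and $16\delta+8 \leq 1.231k$ by Claim 3.
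For $\zeta:=\delta/k \leq 1/13$ we have
\[ 1-(1-\zeta)^4+8\zeta^2(1-\zeta)^2=\zeta(4+2\zeta-12\zeta^2+7\zeta^3) \leq 4.09\zeta, \]
since $2\zeta-12\zeta^2 \leq 1/12$. Consequently,
\begin{equation}
  \label{E10}
  64(c_r-c_{r-\delta})+8M_0^2 \leq k^3(4.09\delta+1.231).
\end{equation}

We insert (\ref{E7})--(\ref{E10}) into (\ref{E6}). The coefficient of $M-M_0$ is positive, so we may drop that term.
Using $w=k-q+\delta$ in the second step, and Claim 3 and $w \leq \frac{14}{13}k-q$ in the third, we arrive at
\begin{align*}
  \frac{64w}{k^3}(\crn(G)-c_r) &\geq w(0.532k-4.09\delta-4.507)-1.638L_0\\
  &\geq 0.532k(k-q)-3.558k\delta-4.507w-1.638X_0\\
  &\geq 0.006k^2+0.029kq+0.27k+2.8q>0.
\end{align*}
This contradicts $\crn(G) \leq c_r$. Theorem \ref{T2} follows, and with it Theorem \ref{T1}.
\eop

\section{Open problems}
\label{S5}

The bound $r-1$ on the minimum degree does not by itself imply $\crn(G) \geq c_r$, as the octahedron shows for $r=5$.
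It might still do so asymptotically. Lemma \ref{L1} gives $(1-o(1))r^4/114$, whereas $c_r \leq r^4/64$.

\begin{problem}
  \label{P1}
  Does every graph of minimum degree at least $r-1$ have crossing number at least $(1-o(1))\crn(K_r)$, as $r$ tends to infinity?
\end{problem}

Apart from the minimum degree, criticality entered our proof through Theorem \ref{T3} and Theorem \ref{T5}.
The proof of Theorem \ref{T3} exchanges colors along Kempe chains, which is not possible when every vertex has its own list of colors.

\begin{problem}
  \label{P2}
  Is it true for all large $r$ that every graph of list chromatic number at least $r$ has crossing number at least $\crn(K_r)$?
\end{problem}

\end{document}
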